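\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\m}{\mathfrak m}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\A}{\mathcal A}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Min-max minimal hypersurfaces in non-smooth spaces]
{Min-max minimal hypersurfaces in non-smooth spaces with $\mathrm{Ric}>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a non-collapsed $\RCD(K,N)$ space with $K>0$ and $N\geq3$, for instance an Alexandrov space of curvature at least one. We prove that $X$ contains a closed minimal hypersurface: its min-max width is the perimeter of a set that minimizes perimeter in all balls of a definite radius. The statement is false for $N=2$.
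\end{abstract}

\maketitle

\section{Introduction}

Almgren \cite{Alm}, Pitts \cite{Pit} and Schoen--Simon \cite{SS} proved that every closed Riemannian manifold contains a closed minimal hypersurface. Much of comparison geometry has since been extended to $\RCD$ spaces, the metric measure spaces with a synthetic lower Ricci bound, and minimal boundaries in these spaces now have a regularity theory \cite{MS}. Whether such a space contains any closed minimal hypersurface has, to our knowledge, remained open. If the curvature bound is positive, minimization cannot produce one. Min-max theory depends on smooth isotopies, varifolds and curvature estimates, none of which is available. We settle the existence problem for non-collapsed spaces of positive curvature.

After scaling, $X$ is an $\RCD(N-1,N)$ space with reference measure $\m=\mathcal H^N$, possibly with boundary. Write $P(E)$ for the perimeter of $E\subset X$. A set $E$ of finite perimeter \emph{minimizes in a ball} $B$ if $P(E)\leq P(F)$ whenever $E\sd F\subset B$. It is \emph{locally minimizing} in an open set $\Omega$ if it minimizes in some ball about each point of $\Omega$. This is the notion of minimal boundary in \cite{MS}. In a smooth manifold it holds for every domain bounded by a smooth embedded minimal hypersurface. A \emph{sweepout} is an $L^1$-continuous path of sets $\{E_t\}$ from $\emptyset$ to $X$, and the \emph{width} is
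\[
W(X)=\inf_{\{E_t\}}\ \sup_t P(E_t).
\]

\begin{theorem}\label{main}
For $N\geq3$ and $v>0$ there is $r_0=r_0(N,v)>0$ with the following property. Every non-collapsed $\RCD(N-1,N)$ space $X$ with $\m(X)\geq v$ contains a set $E$ such that
\begin{enumerate}
\item $E$ minimizes in every ball of radius $r_0$;
\item $P(E)=W(X)>0$;
\item $E$ has least perimeter among the sets of positive perimeter that are locally minimizing in $X$;
\item the parallel sets of $E$ form a sweepout whose perimeter is maximal only at $E$.
\end{enumerate}
\end{theorem}

\begin{rmk}
The theorem applies to all Alexandrov spaces of curvature $\geq1$ and dimension at least three \cite{Pet,ZZ}, and to non-collapsed limits of manifolds of dimension $N\geq3$ with $\mathrm{Ric}\geq N-1$. It also applies to convex bodies in $S^N$ with no assumption on their boundary, where it gives a free boundary minimal hypersurface. If $X$ has no boundary, then by \cite{MS} the hypersurface $\partial E$ is a H\"older manifold outside a closed set of Hausdorff dimension at most $N-3$.
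\end{rmk}

\begin{rmk}\label{dim2}
For $N=2$ there may be no locally minimizing set of positive perimeter at all (see Appendix A). This reflects a classical phenomenon. Every convex surface carries closed quasigeodesics \cite{Pog}, but a typical one has no closed geodesic \cite{Gru}. We make no claim about collapsed spaces or about curvature bounds $K\leq0$.
\end{rmk}

\begin{rmk}
The uniform radius in (1) appears to be new also for smooth manifolds. In that case our argument produces the min-max hypersurface in every dimension from the regularity theory of perimeter minimizers, without the theory of stable hypersurfaces.
\end{rmk}

The uniform radius has the following consequence.

\begin{theorem}\label{continuity}
Let $X_i$ and $X$ be as in Theorem \ref{main}, with the same $N$ and $v$, and let $X_i\to X$ in the Gromov--Hausdorff sense. Then $W(X_i)\to W(X)$. The sets $E_i\subset X_i$ given by Theorem \ref{main} subconverge to a locally minimizing set of perimeter $W(X)$.
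\end{theorem}

\vspace{1em}
In smooth manifolds of positive Ricci curvature the first width is well understood. Zhou \cite{Z1,Z2}, following Marques--Neves \cite{MN}, identified it with the least area of a minimal hypersurface, one-sided ones being counted twice. Ketover--Marques--Neves \cite{KMN} excluded the one-sided case by their catenoid estimate; see \cite{Ram,Bel} for high dimensions. Z.~Wang \cite{Wan} treated manifolds with $\mathrm{Ric}\geq0$ and convex boundary, and the free boundary regularity theory was recently extended to high dimensions in \cite{BLPS}. Chodosh--Liokumovich--Spolaor \cite{CLS} and Bellettini--Marshall-Stevens \cite{BMS} found that an unstable direction forces a min-max hypersurface to have minimizing properties near its singular points. All of these results start from a hypersurface supplied by the smooth theory.

In singular spaces, existence results that we know of require a special structure. They cover convex polyhedra in $\mathbb R^3$ \cite{Jos}, locally wedge-shaped manifolds \cite{MW}, and quotients of smooth manifolds \cite{TW}. Under a lower Ricci bound alone, Ding \cite{Din} and Mondino--Semola \cite{MS} studied minimizing boundaries that are assumed to exist.

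\vspace{1em}
Our argument builds on the scheme of \cite{Wan}, which has two steps. The level sets of the distance function place every minimal hypersurface at the top of a sweepout. Then, as in \cite{KMN}, the second order loss of area along these level sets pays for a surgery near a point. Both steps can be phrased through an upper bound for the Laplacian of a distance function, and this bound survives in $\RCD$ spaces.

The missing ingredient is a hypersurface to start with, and we use the second step to construct one. We replace sweepouts by finite chains of sets. At each step a set may grow inside one ball of radius $r$, and it may shrink \emph{arbitrarily}. Discrete families, and the exchange of modifications made in disjoint regions, go back to Almgren and Pitts. Free shrinking is borrowed from the work of Bienstock--Seymour \cite{BS} on graph searching; see also the monotone sweepouts of Chambers--Liokumovich \cite{CL}. The discrete min-max problem has two possible outcomes. Either it yields a set that minimizes in all small balls, or it yields a set that is stable outside three small balls. In the second case free shrinking gives area bounds around these balls at all larger scales. For $N\geq3$ the balls then have small capacity, and stability contradicts the positive curvature.

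\vspace{1em}
Section \ref{prelim} contains a gluing lemma and two variation inequalities. In Section \ref{sweep} we build a sweepout through each minimal boundary. Section \ref{discrete} introduces the discrete problem, and Section \ref{discretization} compares it with the continuous one. In Section \ref{critical} we prove the alternative described above and exclude its second case. The theorems are proved in Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

Throughout, $X$ is a non-collapsed $\RCD(N-1,N)$ space. Integrals with no measure displayed are taken against $\m$. Sets are Borel, and inclusions between competitors are understood up to null sets. We put $\tau(s)=\min\{1,\max\{0,s\}\}$.

\subsection{Sets of Finite Perimeter}

For a Lipschitz function $f$, the weak gradient $|\nabla f|$ equals the local Lipschitz constant a.e.\ \cite{Che}. It comes from a pointwise scalar product, obeys the product and chain rules, and vanishes a.e.\ on each level set of $f$. The total variation measure $|Du|$ is obtained by relaxing $\int|\nabla u|$ over Lipschitz functions. We write $P(E,\cdot)=|D\chi_E|$.

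The following facts are standard \cite{Mir}. On an open set $O$, the quantity $|Du|(O)$ depends only on $u|_O$ and is lower semicontinuous in $L^1$. Families of sets with bounded perimeter are precompact in $L^1$. The coarea formula $|Du|(X)=\int P(\{u>t\})\,dt$ holds, and
\begin{equation}\label{submod}
P(E\cap F)+P(E\cup F)\leq P(E)+P(F).
\end{equation}
For Lipschitz $\varphi:X\to[0,1]$, the product rule applied to optimal Lipschitz approximations of $\chi_E$ and $\chi_F$ gives
\begin{multline}\label{leibniz}
\big|D\big(\varphi\chi_F+(1-\varphi)\chi_E\big)\big|(X)\\
\leq\int\varphi\,dP(F,\cdot)+\int(1-\varphi)\,dP(E,\cdot)+\int_{E\sd F}|\nabla\varphi|.
\end{multline}

The space $X$ is compact and geodesic, with diameter at most $\pi$. The ratio $\m(B_s(x))/s^N$ is continuous and non-increasing in $s$, and is at most $\omega_N$ \cite{DG}. Hence the number of balls of radius $s$ needed to cover $X$ is bounded in terms of $N$ and $s$, and
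\begin{equation}\label{balls}
P(B_s(x))\leq N\omega_Ns^{N-1}.
\end{equation}
In particular $W(X)<\infty$. The Poincar\'e inequality \cite{Raj} gives $c_N>0$ with
\begin{equation}\label{isop}
P(E)\geq c_N\min\{\m(E),\m(X\setminus E)\}.
\end{equation}

\begin{lemma}[Gluing]\label{glue}
Let $E,F$ have finite perimeter, let $f_1,\dots,f_M$ be $1$-Lipschitz, and let $a<b$. There are $s_i\in(a,b)$ such that, for every $Q$ in the algebra generated by the sets $\{f_i\leq s_i\}$,
\begin{multline*}
P\big((F\cap Q)\cup(E\setminus Q)\big)\leq P(F,Q)+P(E,X\setminus Q)\\
+\frac1{b-a}\sum_{i=1}^M\m\big((E\sd F)\cap\{a<f_i<b\}\big).
\end{multline*}
\end{lemma}

\begin{proof}
Choose $s_i$ where the monotone function $s\mapsto\m((E\sd F)\cap\{f_i\leq s\})$ is differentiable, with derivative at most $\m((E\sd F)\cap\{a<f_i<b\})/(b-a)$. We can write
\[
\chi_Q=\Pi(\chi_{\{f_1\leq s_1\}},\dots,\chi_{\{f_M\leq s_M\}}),
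\]
where $\Pi:[0,1]^M\to[0,1]$ is affine in each variable, so that $|\partial_i\Pi|\leq1$. Define $\varphi_h$ by replacing the $i$-th argument with $\tau((s_i+h-f_i)/h)$. Then $\varphi_h\to\chi_Q$ everywhere as $h\downarrow0$, and $|\nabla\varphi_h|\leq h^{-1}\sum_i\chi_{\{s_i<f_i<s_i+h\}}$ a.e. Apply \eqref{leibniz} and lower semicontinuity.
\end{proof}

\subsection{Two Variation Inequalities}

Let $E$ be locally minimizing in an open set $\Omega$, with $P(E)>0$. Put
\[
\bar E=\spt(\chi_E\m),\qquad \Sigma=\bar E\cap\spt(\chi_{X\setminus E}\m),\qquad d=\dist(\cdot,\bar E).
\]
Then $d=\dist(\cdot,\Sigma)$ and $|\nabla d|=1$ a.e.\ on $\{d>0\}$. Let
\[
Y=\{x:d(x)<\dist(x,X\setminus\Omega)\},
\]
with $Y=X$ if $\Omega=X$. This is an open subset of $\Omega$, and the points of $\bar E$ nearest to a point of $Y$ lie in $\Omega$. We use three known results.

\begin{itemize}
\item[(R1)] \emph{Density estimates} \cite{KKLS}. For each compact $Z\subset\Omega$ there is $c>0$ such that, for $x\in\Sigma\cap Z$ and $s<c$, both $B_s(x)\cap E$ and $B_s(x)\setminus E$ have measure at least $cs^N$, and $P(E,B_s(x))\geq cs^{N-1}$.

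\item[(R2)] \emph{Laplacian comparison} \cite[Theorem 5.2]{MS}, \cite{GMS}. On $Y\cap\{d>0\}$ one has $\Delta d\leq-(N-1)\tan d$. In particular, for Lipschitz $\psi\geq0$ with compact support in this set,
\[
-\int\langle\nabla\psi,\nabla d\rangle\leq-(N-1)\int\psi d.
\]

\item[(R3)] \emph{Gauss--Green formula} \cite{BCM,BPS}. Let $V$ be a bounded vector field whose divergence is a finite signed measure. Let $A$ have finite perimeter, and let $A^{(1)}$ be its set of points of density one. For Lipschitz $\varphi$,
\[
\Big|\int_{A^{(1)}}\varphi\,d(\operatorname{div}V)+\int_A\langle\nabla\varphi,V\rangle\Big|\leq\|V\|_\infty\int|\varphi|\,dP(A,\cdot).
\]
\end{itemize}
By (R1) and a covering argument, for compact $Z\subset\Omega$ and small $t$,
\begin{equation}\label{mink}
\m\big(Z\cap\{\dist(\cdot,\Sigma)<t\}\big)\leq C_Zt.
\end{equation}
So $\bar E=E$ a.e.\ in $\Omega$. By (R1), a point of $\Omega$ has density one for $X\setminus E$ exactly when $d>0$ there.

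The first inequality plays the role of the free variation formula of \cite{Wan}. Compare also the estimates for equidistant sets in \cite{MS,APPS}.

\begin{lemma}[First variation]\label{first}
For every Lipschitz $\varphi\geq0$ with compact support in $Y$,
\begin{equation}\label{flux}
-\int\langle\nabla\varphi,\nabla d\rangle\leq\int\varphi\,dP(E,\cdot)-(N-1)\int\varphi d.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi\geq0$ be Lipschitz and supported in a compact set $Z\subset Y$. Test (R2) with $\psi\,\tau(d/\varepsilon-1)$ and let $\varepsilon\to0$. By \eqref{mink},
\[
-\int\langle\nabla\psi,\nabla d\rangle\leq\limsup_{\varepsilon\to0}\frac1\varepsilon\int_{\{\varepsilon<d<2\varepsilon\}}\psi\leq2C_Z\sup\psi.
\]
Now let $\zeta:X\to[0,1]$ be a Lipschitz cut-off with compact support in $Y$. Applying this bound to $\zeta\pm\psi$, for $|\psi|\leq1$ supported in $\{\zeta=1\}$, shows that $\Delta d$ is a signed Radon measure on $Y$. Thus the divergence of $V=\zeta\nabla d$ is a finite signed measure. Choose $\zeta=1$ near $\spt\varphi$ and apply (R3) with $A=X\setminus E$. Since $\nabla d=0$ a.e.\ on $\{d=0\}$,
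\[
-\int\langle\nabla\varphi,\nabla d\rangle\leq\int\varphi\,dP(E,\cdot)+\int_{\{d>0\}}\varphi\,d(\Delta d).
\]
The last term is at most $-(N-1)\int\varphi d$ by (R2).
\end{proof}

We call $E$ \emph{stable in} $\Omega$ if there is $\delta>0$ such that $P(E)\leq P(G)$ whenever $E\sd G\subset\Omega$ and $\m(E\sd G)\leq\delta$. Such a set is locally minimizing in $\Omega$, because small balls have small measure.

\begin{lemma}[Second variation]\label{second}
Let $E$ be stable in $\Omega$. Let $\eta:X\to[0,1]$ and $g\geq0$ be Lipschitz functions with compact support in $\Omega$, such that $|\nabla\eta|^2\leq g$ a.e. If $\eta=1$ on an open set $O$, then
\[
(N-1)P(E,O)\leq16\int g\,dP(E,\cdot).
\]
\end{lemma}

\begin{proof}
We may assume $P(E)>0$. For small $t>0$ the function $\varphi=(\eta-d/t)_+$ has compact support in $Y$. For $0<\sigma<1$, the set $\{u>\sigma\}$, where $u=\varphi+(1-\varphi)\chi_E$, differs from $E$ only in $\spt\eta\cap\{0<d<t\}$. This set has measure at most $\delta$ when $t$ is small. Stability, the coarea formula and \eqref{leibniz} give
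\[
P(E)\leq|Du|(X)\leq\int(1-\varphi)\,dP(E,\cdot)+\int_{\{d>0\}}|\nabla\varphi|.
\]
Combining this with \eqref{flux}, we obtain
\[
(N-1)\int\varphi d\leq\int_{\{d>0\}}\big(|\nabla\varphi|+\langle\nabla\varphi,\nabla d\rangle\big).
\]
The last integrand vanishes a.e.\ outside $\{d<t\eta\}$. On $\{0<d<t\eta\}$ we have $t\nabla\varphi=t\nabla\eta-\nabla d$. For a unit vector $e$ and any vector $z$,
\[
|z-e|+\langle z-e,e\rangle\leq\tfrac12\big(1+|z-e|^2\big)+\langle z,e\rangle-1=\tfrac12|z|^2.
\]
Therefore
\begin{equation}\label{stab}
(N-1)\int\varphi d\leq\frac t2\int_{\{0<d<t\}}g.
\end{equation}

On $O\cap\{t/4<d<t/2\}$ we have $\varphi d\geq t/8$. The functions $\tau(2-4d/t)$ converge to $\chi_E$ in $L^1(O)$, so lower semicontinuity gives
\[
\liminf_{t\to0}\frac4t\,\m\big(O\cap\{t/4<d<t/2\}\big)\geq P(E,O).
\]
Hence $\liminf t^{-2}\int\varphi d\geq P(E,O)/32$. On the other hand, \eqref{flux} applied to $g(1-d/t)_+$ gives
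\[
\frac1t\int_{\{0<d<t\}}g\leq\int g\,dP(E,\cdot)+\int_{\{0<d<t\}}|\nabla g|,
\]
and the last term tends to zero. Divide \eqref{stab} by $t^2$ and let $t\to0$.
\end{proof}

\section{Continuous sweepouts}\label{sweep}

The \emph{parallel sets} of $E$ are
\[
E_t=\begin{cases}
\{\dist(\cdot,\bar E)\leq t\},&0\leq t\leq\pi,\\
\{\dist(\cdot,\overline{X\setminus E})>-t\},&-\pi\leq t<0,
\end{cases}
\]
where the bar denotes the support, as in Section \ref{prelim}.

\begin{proposition}\label{optimal}
Let $E$ be locally minimizing in $X$, with $P(E)>0$. Then $\{E_t\}$ is a sweepout, $E_0=E$, and $P(E_t)<P(E)$ for $t\neq0$. In particular $P(E)\geq W(X)$.
\end{proposition}

\begin{proof}
Let $t\geq0$ and $h>0$. Lemma \ref{first} with $\varphi=\tau((t+h-d)/h)$ gives
\[
\frac1h\,\m(\{t<d<t+h\})\leq P(E)-(N-1)\int_{\{d\leq t\}}d.
\]
So the positive level sets of $d$ are null, and $t\mapsto E_t$ is $L^1$-continuous on $[0,\pi]$, with $E_0=E$ and $E_\pi=X$. The left side equals $\int|\nabla\varphi|$, and $\varphi\to\chi_{E_t}$ as $h\to0$. Thus
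\[
P(E_t)\leq P(E)-(N-1)\int_{\{d\leq t\}}d.
\]
The integral is positive for $t>0$, since $X$ is connected and $d\not\equiv0$. The same argument for $X\setminus E$ handles $t<0$.
\end{proof}

\section{The discrete setting}\label{discrete}

Fix $r>0$.

\begin{definition}
A \emph{chain} from $E$ to $F$ is a finite sequence of sets of finite perimeter $E=E_0,E_1,\dots,E_m=F$ such that
\[
E_i\setminus E_{i-1}\subset B_r(x_i)\quad\text{for some }x_i\in X,\qquad 1\leq i\leq m.
\]
Its \emph{height} is $\max_iP(E_i)$. The \emph{discrete width} $W_r$ is the infimum of the heights of chains from $\emptyset$ to $X$.
\end{definition}

One step of a chain may pass to any subset, or make any change inside a ball of radius $r$. The next lemma adapts an argument of \cite{BS}. It shows that shrinking does not help to lower the width.

\begin{lemma}\label{nested}
If there is a chain from $\emptyset$ to $X$ of height at most $h$, then there is one with $E_0\subset E_1\subset\dots\subset E_m$.
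\end{lemma}

\begin{proof}
Fix $m$ and the points $x_i$ of the given chain. The chains from $\emptyset$ to $X$ with these data and height at most $h$ form a compact set in $L^1$. Among those that minimize $\sum P(E_i)$, choose one that minimizes $\sum\m(E_i)$.

Suppose $\m(E_i\setminus E_{i+1})>0$, so that $1\leq i\leq m-2$. Replacing $E_i$ by $E_i\cap E_{i+1}$ gives a chain with the same points $x_i$, and so does replacing $E_{i+1}$ by $E_i\cup E_{i+1}$. If $P(E_i\cap E_{i+1})\leq P(E_i)$, the first replacement contradicts our choice. Otherwise $P(E_i\cup E_{i+1})<P(E_{i+1})$ by \eqref{submod}, and the second one does.
\end{proof}

\begin{lemma}\label{lower}
If $\m(X)\geq v$ and $\omega_Nr^N\leq v/3$, then $W_r\geq w_0:=c_Nv/3$.
\end{lemma}

\begin{proof}
In a chain from $\emptyset$ to $X$, the first set of measure at least $\m(X)/3$ has measure at most $2\m(X)/3$. Apply \eqref{isop}.
\end{proof}

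\section{Discretization}\label{discretization}

\begin{lemma}\label{interp}
There is $L=L(N,r)$ such that any two sets $E,F$ of finite perimeter are joined by a chain from $E$ to $F$ of height at most
\[
\max\{P(E),P(F)\}+L\,\m(E\sd F).
\]
\end{lemma}

\begin{proof}
Cover $X$ by $M\leq M(N,r)$ balls $B_{r/2}(x_i)$. Apply Lemma \ref{glue} with $f_i=\dist(\cdot,x_i)$ and $(a,b)=(r/2,r)$. The cells
\[
Q_i=\{f_i\leq s_i\}\setminus\bigcup_{j<i}\{f_j\leq s_j\}\subset B_r(x_i)
\]
partition $X$. Replace $E$ by $F$ in one cell at a time, beginning with the cells where $P(F,Q_i)\leq P(E,Q_i)$. If $Q$ is the union of the cells treated so far, then $P(F,Q)+P(E,X\setminus Q)$ starts at $P(E)$, first decreases, and then increases to $P(F)$. So Lemma \ref{glue} gives the bound with $L=2M(N,r)/r$.
\end{proof}

Applying the lemma to a fine subdivision of a path, we obtain:

\begin{corollary}\label{path}
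If $\{E_t\}_{t\in[0,1]}$ is $L^1$-continuous and $\sup_tP(E_t)<h$, then there is a chain from $E_0$ to $E_1$ of height less than $h$. In particular $W_r\leq W(X)$.
\end{corollary}

\section{Local minimality of the min-max set}\label{critical}

\subsection{An Alternative}

Put $\Lambda=3\cdot2^{N-1}(N+2)\,\omega_N$.

\begin{proposition}\label{alternative}
Suppose $W_r>0$. Then at least one of the following holds.
\begin{itemize}
\item[(I)] There is a set $E$ with $P(E)=W_r$ that minimizes in every ball of radius $r/2$.
\item[(II)] There are a set $C$ of finite perimeter and points $p^1,p^2,p^3$ with the following properties, where $\rho=\dist(\cdot,\{p^1,p^2,p^3\})$. The set $C$ is stable in $\{\rho>4r\}$, and for all $s\geq3r$,
\begin{equation}\label{area}
P(C,\{\rho<s\})\leq\Lambda s^{N-1},\qquad P(C,\{\rho>s\})\geq W_r-\Lambda(2s)^{N-1}.
\end{equation}
\end{itemize}
\end{proposition}

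\begin{proof}
Write $w=W_r$. For a set $E$ of finite perimeter define its deficit
\[
D(E)=\sup\{P(E)-P(F):E\sd F\subset B_r(x)\text{ for some }x\in X\}.
\]

\medskip
\emph{Case 1: there are sets $E_j$ with $P(E_j)\to w$ and $D(E_j)\to0$.}
Pass to a subsequence such that $E_j\to E$ in $L^1$ and $P(E_j,\cdot)\rightharpoonup\mu$. Then $\mu\geq P(E,\cdot)$ by lower semicontinuity.

Fix $x\in X$, put $f=\dist(\cdot,x)$, and let $0<a<a'<b<r$. Let $F$ have finite perimeter, with $F\sd E\subset B_a(x)$. By Lemma \ref{glue} we glue $F$ inside $\{f\leq s_j\}$ to $E_j$ outside, for some $s_j\in(a',b)$. The error tends to zero, since $F=E$ on $\{f>a'\}$. The glued set differs from $E_j$ only in $B_r(x)$, so
\[
P(E_j,\{f\leq s_j\})\leq P(F,\{f\leq s_j\})+D(E_j)+o(1).
\]
Hence $\mu(\{f\leq a\})\leq P(F,\{f\leq b\})$. Letting $b\downarrow a$, we get
\[
P(E,\{f\leq a\})\leq\mu(\{f\leq a\})\leq P(F,\{f\leq a\}).
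\]
Thus $E$ minimizes in $B_a(x)$. Taking $F=E$ shows that $\mu=P(E,\cdot)$ on $B_a(x)$. As $x$ is arbitrary, $P(E)=\mu(X)=w$, and (I) holds.

\medskip
\emph{Case 2: there is $\gamma\in(0,w)$ such that $D(E)>2\gamma$ whenever $|P(E)-w|\leq\gamma$.}
This is the only other possibility. Let $\A$ be the family of sets that can be reached from $\emptyset$ by a chain of height less than $w$. Then $\emptyset\in\A$ and $X\notin\A$.

For $j>1/\gamma$, Lemma \ref{nested} gives a nested chain $E_0,\dots,E_m$ from $\emptyset$ to $X$ of height at most $w+1/j$. If $P(E_i)\leq w-\gamma$, put $E_i'=E_i$. Otherwise change $E_i$ inside a ball of radius $r$ to obtain $E_i'$ with $P(E_i')\leq w-\gamma$. Since $E_0'=\emptyset$ and $E_m'=X$, there is $i$ with $E_i'\in\A$ and $E_{i+1}'\notin\A$. Set
\[
(C_j^0,C_j^1,C_j^2,C_j^3)=(E_i',E_i,E_{i+1},E_{i+1}').
\]
Then
\begin{equation}\label{bridge}
C_j^0\in\A,\quad C_j^3\notin\A,\quad P(C_j^0),P(C_j^3)\leq w-\gamma,\quad\max_kP(C_j^k)\leq w+\tfrac1j.
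\end{equation}
Because the chain is nested, there are points $p_j^k$ with $C_j^{k-1}\sd C_j^k\subset B_r(p_j^k)$ for $k=1,2,3$. Pass to a subsequence such that $p_j^k\to p^k$ and $C_j^0\to C$ in $L^1$, and define $\rho$ as in (II). After discarding finitely many $j$, the four sets $C_j^k$ agree on $\{\rho>2r\}$. By \eqref{bridge},
\begin{equation}\label{nochain}
\text{there is no chain from $C_j^0$ to $C_j^3$ of height less than $w$.}
\end{equation}

\begin{claim}\label{c1}
For $s\geq3r$ we have $P(C_j^0,\{\rho>s\})\geq w-\Lambda s^{N-1}$.
\end{claim}

Apply Lemma \ref{glue} to $E=C_j^0$, $F=\emptyset$, the function $\rho$ and the interval $(s,2s)$. We get $s'\in(s,2s)$ such that $A=C_j^0\cap\{\rho>s'\}$ satisfies
\[
P(A)\leq P(C_j^0,\{\rho>s\})+3\cdot2^N\omega_Ns^{N-1}.
\]
The sets $A_\sigma=A\cup\{\rho<\sigma\}$, $0\leq\sigma\leq2s$, form an $L^1$-continuous path. By \eqref{submod} and \eqref{balls},
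\[
P(A_\sigma)\leq P(A)+3N\omega_N(2s)^{N-1}\leq P(C_j^0,\{\rho>s\})+\Lambda s^{N-1}.
\]
Moreover $A_0\subset C_j^0$ and $C_j^3\subset A_{2s}$. Suppose the claim fails. Shrink $C_j^0$ to $A_0$, pass to $A_{2s}$ by Corollary \ref{path}, and shrink $A_{2s}$ to $C_j^3$. This chain contradicts \eqref{nochain}.

\begin{claim}\label{c2}
Let $\delta=\gamma/(3L)$, with $L$ as in Lemma \ref{interp}, and let $3r\leq a<b$. If $G$ has finite perimeter, $G=C$ on $\{\rho<b\}$ and $\m(G\sd C)\leq\delta$, then
\[
\limsup_{j\to\infty}P(C_j^0,\{\rho\geq b\})\leq P(G,\{\rho>a\}).
\]
\end{claim}

Apply Lemma \ref{glue} to $E=G$, $F=C_j^0$, the function $\rho$ and the interval $(a,b)$. With the resulting $Q_j=\{\rho\leq s_j\}$, put
\[
\tilde C_j^k=(C_j^k\cap Q_j)\cup(G\setminus Q_j),\qquad k=0,1,2,3.
\]
Since $\m((G\sd C_j^0)\cap\{\rho<b\})\to0$, we have
\[
P(\tilde C_j^0)-P(C_j^0)\leq P(G,\{\rho>a\})-P(C_j^0,\{\rho\geq b\})+o(1).
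\]
The measure $P(\tilde C_j^k,\cdot)-P(C_j^k,\cdot)$ vanishes on $\{\rho<a\}$ and does not depend on $k$ on $\{\rho>2r\}$. These two open sets cover $X$, so $P(\tilde C_j^k)-P(C_j^k)$ does not depend on $k$.

Suppose the claim fails. Then along a subsequence this difference is at most $-\theta$, for some $\theta>0$. For large $j$ in the subsequence, $\tilde C_j^0,\dots,\tilde C_j^3$ is a chain of height at most $w+1/j-\theta<w$. Also $\m(\tilde C_j^k\sd C_j^k)\leq2\delta$ for large $j$. By \eqref{bridge} and Lemma \ref{interp}, there are chains from $C_j^0$ to $\tilde C_j^0$ and from $\tilde C_j^3$ to $C_j^3$ of height at most $w-\gamma+2L\delta<w$. Together the three chains contradict \eqref{nochain}, and the claim follows.

\medskip
We now verify (II). Since $P(C_j^0)<w$, Claim \ref{c1} gives $P(C_j^0,\{\rho<s\})\leq\Lambda s^{N-1}$. Lower semicontinuity yields the first inequality in \eqref{area}. The second follows from Claim \ref{c2} with $G=C$ and $(a,b)=(s,2s)$, together with Claim \ref{c1} at scale $2s$.

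Finally, let $G$ have finite perimeter, with $G\sd C\subset\{\rho>4r\}$ and $\m(G\sd C)\leq\delta$. For $b\in(3r,4r)$, lower semicontinuity and Claim \ref{c2} give
\[
P(C,\{\rho>b\})\leq P(G,\{\rho>3r\}).
\]
Let $b\downarrow3r$. The perimeter measures of $C$ and $G$ agree on $\{\rho<4r\}$, so $P(C)\leq P(G)$. Thus $C$ is stable in $\{\rho>4r\}$.
\end{proof}

\subsection{Excluding the Second Case}

So far we have not used $N\geq3$. It enters through the logarithmic cut-off, as in the catenoid estimate of \cite{KMN,Wan}.

\begin{proposition}\label{exclude}
Let $N\geq3$ and $\m(X)\geq v$. There is $r=r(N,v)>0$ for which $W_r\geq w_0$ and alternative \textup{(II)} does not occur.
\end{proposition}

\begin{proof}
Choose $R\in(0,1/4]$ with $\Lambda(2R)^{N-1}\leq w_0/2$. Then choose $r$ so small that $\omega_Nr^N\leq v/3$ and
\[
\ell:=\log\frac R{8r}>\max\Big\{3,\frac{192\Lambda}{w_0}\Big\}.
\]
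By Lemma \ref{lower}, $W_r\geq w_0$. Suppose that (II) holds, and put
\[
\eta=\tau\Big(\frac1\ell\log\frac\rho{8r}\Big),\qquad g=\frac{\zeta(\rho)}{\ell^2\rho^2},\qquad O=\{\rho>R\}.
\]
Here $\zeta$ is a Lipschitz function with values in $[0,1]$, equal to $1$ on $[8r,R]$ and supported in $[5r,2R]$. The functions $\eta$ and $g$ have compact support in $\{\rho>4r\}$. We have $|\nabla\eta|^2\leq g$ a.e., and $\eta=1$ on $O$. By \eqref{area}, $P(C,O)\geq w_0/2$.

The support of $g$ is covered by the shells $\{s\leq\rho<2s\}$ with $s=2^k\cdot4r\leq2R$ and $k\geq0$. There are at most $\ell/\log2+3\leq3\ell$ of them. Since $2s\leq1$ and $N\geq3$, \eqref{area} gives $P(C,\{\rho<2s\})\leq4\Lambda s^2$. So each shell contributes at most $4\Lambda/\ell^2$ to $\int g\,dP(C,\cdot)$. Lemma \ref{second} now gives
\[
w_0\leq(N-1)P(C,O)\leq16\int g\,dP(C,\cdot)\leq\frac{192\Lambda}\ell,
\]
contrary to the choice of $\ell$.
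\end{proof}

\section{Proofs of the main theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Take $r$ from Proposition \ref{exclude} and put $r_0=r/2$. By Proposition \ref{alternative} there is a set $E$ that minimizes in every ball of radius $r_0$ and satisfies $P(E)=W_r\geq w_0$. Proposition \ref{optimal} and Corollary \ref{path} give
\[
W(X)\leq P(E)=W_r\leq W(X).
\]
This proves (1) and (2), and shows that
\begin{equation}\label{equal}
W_r=W(X).
\end{equation}
Statements (3) and (4) follow from Proposition \ref{optimal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{continuity}]
The measures $\mathcal H^N$ converge along the sequence \cite{DG}. We may therefore use the following results of \cite[Section 3]{ABS} on $L^1$ convergence of sets in varying spaces. Sets of bounded perimeter subconverge. If they minimize in all balls of a fixed radius, the limit is locally minimizing and the perimeters converge. Every set of finite perimeter in $X$ is, along a subsequence, a limit of sets in $X_i$ with converging perimeters. Finally, measures of symmetric differences pass to the limit.

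The perimeters $P(E_i)=W(X_i)$ lie in $[w_0,N\omega_N\pi^{N-1}]$. So every subsequence has a further subsequence along which $E_i$ converges to a locally minimizing set $E$ with $P(E)=\lim W(X_i)>0$. By Proposition \ref{optimal}, $W(X)\leq\lim W(X_i)$.

For the reverse inequality, fix $\varepsilon>0$ and let $r$ and $L$ be as above; they do not depend on $i$. From a sweepout of $X$ choose sets $\emptyset=F^0,\dots,F^m=X$ with
\[
P(F^k)<W(X)+\varepsilon,\qquad L\,\m(F^{k-1}\sd F^k)<\varepsilon.
\]
Approximate them by sets in $X_i$, using $\emptyset$ and $X_i$ at the ends. For large $i$ in a further subsequence, the approximating sets satisfy the same strict inequalities. Lemma \ref{interp} and \eqref{equal} then give $W(X_i)\leq W(X)+2\varepsilon$. Hence $P(E)=\lim W(X_i)=W(X)$. Since the initial subsequence was arbitrary, $W(X_i)\to W(X)$.
\end{proof}

\appendix
\section*{Appendix A: Non-existence in dimension two}

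\begin{proof}[Proof of the statement in Remark \ref{dim2}]
Let $X$ be an equilateral geodesic triangle in the unit sphere $S^2$, so small that its angles are acute and its diameter is less than $\pi/2$. Being convex, it is a non-collapsed $\RCD(1,2)$ space. Suppose that $E$ is locally minimizing in $X$ and $P(E)>0$.

Away from the vertices, the relative boundary of $E$ consists of disjoint geodesic chords that meet the sides orthogonally. No chord is orthogonal to two sides, since their common vertex would then be at distance $\pi/2$ from it. So the boundary is an altitude, issuing from a vertex $q$. From a point of the altitude close to $q$, drop the perpendicular to a side through $q$. This cuts off a small right triangle. Adding it to $E$, or removing it from $E$, replaces the hypotenuse by a shorter leg. Hence $E$ minimizes in no ball about $q$, a contradiction.
\end{proof}

\end{document}
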